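\documentclass[11pt,a4paper,reqno]{amsart}
\usepackage[margin=28mm]{geometry}
\usepackage{amsmath,amssymb,amsthm,esint,dsfont}
\theoremstyle{plain}
\newtheorem{theorem}{Theorem}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newcommand{\R}{\mathbb R}
\newcommand{\Z}{\mathbb Z}
\newcommand{\1}{\mathds 1}
\newcommand{\eps}{\varepsilon}
\newcommand{\cA}{\mathcal A}
\newcommand{\cC}{\mathcal C}
\newcommand{\cD}{\mathcal D}
\newcommand{\cE}{\mathcal E}
\newcommand{\cK}{\mathcal K}
\newcommand{\cL}{\mathcal L}
\newcommand{\cN}{\mathcal N}
\newcommand{\cP}{\mathcal P}
\newcommand{\cT}{\mathcal T}
\newcommand{\cW}{\mathcal W}
\newcommand{\dd}{\,\mathrm d}
\newcommand{\la}{\langle}
\newcommand{\ra}{\rangle}
\DeclareMathOperator{\Tr}{Tr}
\DeclareMathOperator{\dv}{div}
\allowdisplaybreaks

\title[Energy-critical NLS from pair interactions]{Derivation of the 3D energy-critical NLS from Bose gases with pair interactions of zero scattering length}
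\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We derive the 3D quintic NLS from the dynamics of $N$ bosons that interact only in pairs. The potential has range $N^{-1/2}$ and zero scattering length, and the quintic coupling constant is the three-body scattering hypervolume that it generates. A small detuning of the scattering length adds a cubic term of either sign. The result holds for all times, for every condensate in $H^1$, and for all condensed initial states with energy $O(N)$. It requires a stability condition on the potential, which we verify for an explicit family.
\end{abstract}

\maketitle
\setcounter{tocdepth}{1}
\tableofcontents

\section{Introduction}

This paper concerns the microscopic origin of the energy-critical nonlinear Schr\"odinger equation (NLS)
\begin{equation}\label{eq:NLS}
i\partial_t\varphi=-\Delta\varphi+b|\varphi|^2\varphi+\frac D2|\varphi|^4\varphi,\qquad \varphi(0)=\varphi_0\in H^1(\R^3),
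\end{equation}
with $D>0$ and $b\in\R$. Its global well-posedness is due to Colliander, Keel, Staffilani, Takaoka and Tao \cite{CKSTT} for $b=0$, and to Zhang \cite{Zhang} and Tao, Visan and Zhang \cite{TVZ} in general.

In the existing derivations of \eqref{eq:NLS}, the quintic term comes from a three-body potential $N^{6\beta-2}V_3(N^\beta(x-y,x-z))$ that is put into the Hamiltonian. After the work of T.~Chen and Pavlovi\'c \cite{CP} in lower dimensions, X.~Chen and Holmer \cite{CH} treated $\beta<1/9$ on the torus, and Nam and Salzmann \cite{NS} treated $\beta<1/6$ on $\R^3$. The critical case $\beta=1/2$, posed in \cite{NS}, was recently solved by Triay and Visconti \cite{TV}; see \cite{NRT} for the ground state. Pair interactions, in contrast, are known to give the cubic equation, with a coupling constant proportional to the scattering length \cite{ESY,Pickl,BOS}.

Physics predicts that no three-body force is needed. Tan \cite{Tan} found that a pair potential determines a three-body scattering hypervolume $D$, which becomes the leading interaction parameter when the scattering length is tuned to zero. Near such a zero the condensate should obey \eqref{eq:NLS}, and for $b<0$ it should form self-bound droplets \cite{Bulgac,Zwerger}.

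We prove that the dynamics is indeed given by \eqref{eq:NLS}. We consider
\begin{equation}\label{eq:HN}
H_N=\sum_{j=1}^N-\Delta_{x_j}+\sum_{1\le i<j\le N}N\big(V+N^{-1/2}v\big)\big(N^{1/2}(x_i-x_j)\big)
\end{equation}
on the bosonic space $L^2_s(\R^{3N})$, where $V$ has zero scattering length and $v$ is a detuning. To our knowledge, this is the first derivation of the 3D quintic NLS from a Hamiltonian with pair interactions only.

The interaction in \eqref{eq:HN} is stronger by a factor $N^{1/2}$ than in the usual Gross--Pitaevskii regime, and it has no sign. A typical configuration contains about $N^{1/2}$ colliding pairs, so the kinetic and potential energies are both of order $N^{3/2}$. They cancel at this order. The remainder, of order $N$, includes the contribution of the $O(1)$ colliding triples, and this produces the quintic term.

\section{Main results}

\subsection{Convergence of reduced density matrices}
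Let $V$ and $v$ be real, continuous, radial and supported in the unit ball. Put
\[
h_n^0=\sum_{i=1}^n-\Delta_{x_i}+\sum_{1\le i<j\le n}V(x_i-x_j)\quad\text{on }L^2_s(\R^{3n}).
\]
For a configuration $X=(x_1,\dots,x_n)$ we define
\[
\nu_i(\ell)=\#\{j\ne i:|x_i-x_j|\le\ell\},\qquad \cW_\ell=\sum_i\nu_i(\ell)\1(\nu_i(\ell)\ge2).
\]
Thus $\cW_\ell$ counts close pairs, but ignores isolated ones. We make three assumptions.

\medskip\noindent
\textbf{(A1) Zero scattering length.} The equation $-2\Delta f+Vf=0$ has a positive radial solution with $f=1$ outside the unit ball. Equivalently, $V=2(|\nabla w|^2-\Delta w)$ with $w=-\log f\in C^2$ radial and supported in the unit ball.

\medskip\noindent
\textbf{(A2) Stability.} There is $\delta>0$ such that $h_n^0\ge\delta\,\cW_6$ for all $n$.

\medskip
Translation-invariant functions of three points will be regarded as functions of $(x_2-x_1,x_3-x_1)\in\R^6$. For $J=f(x_1-x_2)f(x_1-x_3)f(x_2-x_3)$ we have
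\[
h_3^0J=W_3J,\qquad W_3=-2\sum_{\rm cyclic}\nabla w(x_1-x_2)\cdot\nabla w(x_1-x_3),
\]
and $W_3$ has compact support in $\R^6$. The coupling constants are
\begin{equation}\label{eq:D}
D=\inf\Big\{\int_{\R^6}\psi\,h_3^0\psi:\ \psi-J\in C_c^2(\R^6;\R)\Big\},\qquad b=\int_{\R^3}vf^2.
\end{equation}
The first is the variational form of Tan's hypervolume, in our units.

\medskip\noindent
\textbf{(A3) Positive hypervolume.} $D>0$.

\medskip
Condition (A2) is a quantitative way of saying that no number of particles can bind. By Lemma \ref{lem:count} below, the radius $6$ may be replaced by any larger number. We have not tried to deduce (A3) from (A2).

We write $\gamma^{(p)}_\Psi$ for the $p$-particle density matrix of $\Psi$, normalized to have trace one.

\begin{theorem}[Convergence of reduced density matrices]\label{thm:1}
Assume {\rm(A1)--(A3)}. Let $\varphi(t)$ solve \eqref{eq:NLS} with the constants \eqref{eq:D}, where $\varphi_0\in H^1(\R^3)$ and $\|\varphi_0\|_{L^2}=1$. Let $\Psi_N(t)=e^{-itH_N}\Psi_{N,0}$, where the unit vectors $\Psi_{N,0}\in L^2_s(\R^{3N})$ satisfy
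\begin{equation}\label{eq:data}
\Tr\big|\gamma^{(1)}_{\Psi_{N,0}}-|\varphi_0\ra\la\varphi_0|\big|\to0,\qquad \la\Psi_{N,0},H_N\Psi_{N,0}\ra\le CN.
\end{equation}
Then for every $T>0$ and $p\ge1$,
\[
\lim_{N\to\infty}\ \sup_{|t|\le T}\ \Tr\big|\gamma^{(p)}_{\Psi_N(t)}-|\varphi(t)^{\otimes p}\ra\la\varphi(t)^{\otimes p}|\big|=0 .
\]
Initial states satisfying \eqref{eq:data} exist for every such $\varphi_0$.
\end{theorem}

For $v=0$ the limit is the pure quintic equation. For $b$ sufficiently negative, \eqref{eq:NLS} has solitons of mass one \cite{KOPV}, and the theorem shows that the many-body dynamics follows these droplets on every bounded time interval.

The energy bound in \eqref{eq:data} forces the initial state to have the right pair correlations; the product state $\varphi_0^{\otimes N}$ has energy of order $N^{3/2}$ when $V\ne0$. It does not prescribe the three-body correlations. For comparison, the theorem of \cite{TV} for three-body potentials assumes that $\varphi_0\in H^6$ and that the energy per particle converges to the NLS energy. That theorem gives a rate of convergence, and ours does not.

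\subsection{Stable potentials with zero scattering length}
Seiringer \cite{Sei} proved that a negative scattering length always produces many-body bound states. A potential satisfying (A1) and (A2) therefore lies exactly at the threshold of binding, and it is not obvious that a nonzero one exists. Our second result gives a family of them.

\begin{theorem}[Admissible potentials]\label{thm:2}
Let $\zeta$ be real, radial, Lipschitz and supported in $\{|x|\le1/2\}$, with $\|\zeta\|_{L^2}=1$ and $|\widehat\zeta(p)|\ge c(1+|p|)^{-q}$ for some $c,q>0$. Let $w_0=\zeta*\zeta$. For all sufficiently small $\lambda>0$, the potential
\[
V=2\lambda^2|\nabla w_0|^2-2\lambda\Delta w_0
\]
satisfies {\rm(A1)--(A3)}, and
\[
D=12\tau\lambda^3+O(\lambda^4),\qquad \tau=(2\pi)^{-3}\int_{\R^3}|p|^2\,\widehat{w_0}(p)^3\dd p>0 .
\]
\end{theorem}

For example, $\zeta$ can be a multiple of $e^{-|x|}(\zeta_0*\zeta_0)(x)$, with $\zeta_0\ne0$ real, radial, smooth and supported in $\{|x|<1/4\}$. A third order three-body coupling of this kind was found in formal perturbation theory by Pricoupenko and Petrov \cite{PP}.

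\subsection{Ideas of the proofs}
We first divide the wave function by a Jastrow factor that contains only the isolated pairs, in the spirit of Dyson \cite{Dyson}. This removes the terms of order $N^{3/2}$ exactly. Together with (A2), it lets the energy control the number of close pairs and triples on every length scale. These are local exclusion bounds, and they are close to those of \cite{LPS} and \cite[Proposition 4.1]{TV}.

The main step is an equation of motion for the field. We dress the annihilation operator with the two- and three-body correlations of the particle that it removes, and we compute its commutator with the Hamiltonian on states of bounded energy. The dressing is an oscillating test function as in homogenization \cite{CM}, and it is related to the renormalized operators of \cite{Brooks}. The commutator contains a microscopic three-body term. We replace it by a macroscopic one through a multiscale averaging argument, analogous to the block estimates of \cite{GPV}.

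Following \cite{AN,ALR}, we then describe the limit by a measure on weak solutions of \eqref{eq:NLS}. An energy cutoff, as in \cite{ESY}, makes these solutions bounded in $H^1$, and in that class they are unique.

For Theorem \ref{thm:2} we complete the square in the kinetic energy with a vector field given by a resolvent. It is exact on isolated pairs and gives a positive remainder at high density. The same formula appears in statistics as kernel score matching \cite{SFGHK}. At bounded density the remainder is positive only on average, and we use the Poincar\'e inequality.

\medskip\noindent
\textbf{Organization of the paper.} Section \ref{sec:NLS} treats uniqueness for \eqref{eq:NLS}. Section \ref{sec:energy} contains the energy estimates and Section \ref{sec:comm} the commutator estimate. Sections \ref{sec:thm1} and \ref{sec:thm2} contain the proofs of the two theorems. We write $B_\ell(x)$ for a closed ball, $\la G\ra$ for $\la\Psi,G\Psi\ra$, and $w_{ij}$ for $w(x_i-x_j)$, and similarly for other functions.

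\section{Cubic--quintic equation}\label{sec:NLS}

We use the following result \cite{CKSTT,Zhang}, \cite[Theorem 1.1 and Section 3]{TVZ}. For $D>0$ and $b\in\R$, equation \eqref{eq:NLS} generates a global flow $S_t$ on $H^1(\R^3)$. It preserves the $L^2$ norm, and $(t,u)\mapsto S_tu$ is continuous from $\R\times H^1$ to $H^1$.

We need uniqueness among weak solutions. For the pure quintic equation this question is treated by Chen, Holmer and Shen \cite{CHS}. We include a short proof that covers the cubic term, without claiming novelty.

\begin{lemma}\label{lem:unique}
Let $I\ni0$ be a compact interval. If $u:I\to H^1$ is bounded and weakly continuous, and solves the equation in \eqref{eq:NLS} in the sense of distributions, then $u(t)=S_tu(0)$.
\end{lemma}

\begin{proof}
Call $t_0$ regular if $u(t)=S_{t-t_0}u(t_0)$ for $t$ near $t_0$. We first show that $t_0$ is regular if $u$ is norm continuous at $t_0$. Let $\tilde u(t)=S_{t-t_0}u(t_0)$ and $z=u-\tilde u$. Given $\eta>0$, on a short interval $I'$ around $t_0$ we have $1+|u|^4+|\tilde u|^4\le K_\eta+G(t,x)$, with a constant $K_\eta$ and $\|G(t)\|_{L^{3/2}}\le\eta$. The endpoint Strichartz estimate \cite{KT} on $I'$ gives
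\[
\|z\|_{L^\infty L^2}+\|z\|_{L^2L^6}\lesssim K_\eta|I'|\,\|z\|_{L^\infty L^2}+\eta\|z\|_{L^2L^6}.
\]
All these norms are finite. Taking $\eta$ and then $|I'|$ small gives $z=0$.

The set $\Sigma$ of non-regular times is closed. By weak continuity, $u$ follows the flow on the closure of each component of $I\setminus\Sigma$. Suppose that $\Sigma\neq\emptyset$. The lower semicontinuous function $\|u(t)\|_{H^1}$ on $\Sigma$ has a point of continuity $t_0$, by Baire's theorem. Hence $u|_\Sigma$ is norm continuous at $t_0$. For $t\notin\Sigma$, let $s$ be the point of $\Sigma$ between $t_0$ and $t$ that is closest to $t$. Then $u(t)=S_{t-s}u(s)\to u(t_0)$ in $H^1$ as $t\to t_0$. So $t_0$ is regular, a contradiction.
\end{proof}

\section{Energy estimates}\label{sec:energy}

From now on $\eps=N^{-1/2}$, and we dilate space by $\eps^{-1}$. Then $H_N$ becomes $\eps^{-2}(h^0_N+\eps\sum_{i<j}v_{ij})$, and a one-body function $\xi$ becomes $\xi_\eps(x)=\eps^{3/2}\xi(\eps x)$.

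\subsection{Removing the pair correlations}
Fix a radial $\vartheta\in C_c^\infty(\{|x|<3\};[0,1])$ with $\vartheta=1$ on $B_2(0)$. Like any nonnegative test function, it satisfies $|\nabla\vartheta|^2\lesssim\vartheta$. Fix also $\chi\in C^\infty(\R;[0,1])$ with $\chi=1$ on $(-\infty,1]$ and $\chi=0$ on $[2,\infty)$. For any number of particles, define
\[
U(X)=\frac12\sum_i\chi(\tilde\nu_i)\sum_{j\ne i}w_{ij},\qquad \tilde\nu_i=\sum_{j\ne i}\vartheta_{ij},\qquad F=e^{-U},\qquad A_i=\nabla_i+\nabla_iU .
\]
Let $\cC=\{i:\nu_i(6)\ge2\}$ be the set of \emph{crowded} particles. The next lemma uses only (A1).

\begin{lemma}\label{lem:F}
The following hold with constants independent of $n$.
\begin{enumerate}
\item[(a)] $|U(x,X)-U(X)|\lesssim1$, and $U(X,X')=U(X)+U(X')$ if ${\rm dist}(X,X')\ge3$. For two particles $F=f$. For three particles $F=J$ when the diameter exceeds $6$.
\item[(b)] If $i\notin\cC$, then $\nabla_iU=\sum_{j\ne i}\nabla w_{ij}$ and $\Delta_iU=\sum_{j\ne i}\Delta w_{ij}$. In general,
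\[
|\nabla_iU|^2+|\Delta_iU|\lesssim\nu_i(6),\qquad \sum_{i\in\cC}\big(|\nabla_iU|^2+|\Delta_iU|\big)\lesssim|\cC| .
\]
\item[(c)] $\la h_n^0\ra=\sum_i\|A_i\Psi\|^2+\la W\ra$, where
\[
W=\sum_{i\in\cC}\Big(\Delta_iU-|\nabla_iU|^2+\frac12\sum_{j\ne i}V_{ij}\Big),\qquad |W|\lesssim\cW_6 .
\]
\end{enumerate}
\end{lemma}

\begin{proof}
Call $i$ active if $\tilde\nu_i<2$. Only active particles contribute to $U$ and its derivatives. An active particle has at most one neighbor within distance $2$. Hence each summand of $U$ is bounded, and a ball of radius $3$ contains $O(1)$ active particles. Adding a particle at $x$ creates one summand and changes only those of the active particles in $B_3(x)$. This gives the first claim in (a), and the others follow from the definition.

If $i\notin\cC$, then $\tilde\nu_j\le1$ for every summand $j$ that depends on $x_i$. This gives the identities in (b). In general, the first two derivatives in $x_i$ of a summand $j\ne i$ are bounded. The same holds for the summand $i$, unless $1<\tilde\nu_i<2$. In that case we use
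\[
|\nabla_i\tilde\nu_i|^2\le\nu_i(3)\sum_{j\neq i}|\nabla\vartheta_{ij}|^2\lesssim\nu_i(3),\qquad|\Delta_i\tilde\nu_i|\lesssim\nu_i(3).
\]
All the $\nu_i(3)$ neighbors of such an $i$ are crowded, and each of them is counted by $O(1)$ active particles. This proves (b). For (c), expand $\|A_i\Psi\|^2$ and integrate by parts. The terms with $i\notin\cC$ vanish by (b) and (A1).
\end{proof}

We define the energy norm by
\[
\|\Psi\|_\cE^2=\|\Psi\|^2+\sum_i\|A_i\Psi\|^2+\la\cW_6\ra .
\]
Note that $A_i\Psi=F\nabla_i(\Psi/F)$. By (a), moving at most three particles changes $F$ by a bounded factor. So we may apply Poincar\'e and Sobolev inequalities to $\Psi/F$ in up to three variables, and then restore the weight at the cost of a constant.

\subsection{Counting pairs and triples}

\begin{lemma}\label{lem:count}
For $n\le N$, $\ell\ge1$, $m\ge2$ and $s\ge1$ we have
\begin{align}
\Big\la\sum_i\1(\nu_i(\ell)\ge2)\min\big\{\ell^{-6}\nu_i(\ell)^2,\ \ell^{-3}\nu_i(\ell)\big\}\Big\ra&\lesssim\|\Psi\|_\cE^2,\label{eq:triples}\\
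\Big\la\sum_i\nu_i(\ell)\1(\nu_i(\ell)\ge m)\Big\ra&\lesssim(\ell^6/m+\ell^3)\|\Psi\|_\cE^2,\label{eq:tail}\\
\Big\la\sum_i\nu_i(\ell)\Big\ra&\lesssim\ell^3N^{1/2}\|\Psi\|_\cE^2,\label{eq:pairs}\\
N^{-1/2}\Big\la\sum_i\nu_i(1)\Big\ra&\lesssim s\|\Psi\|^2+(s^{-1}+N^{-1/6})\|\Psi\|_\cE^2.\label{eq:small}
\end{align}
\end{lemma}

\begin{proof}
\emph{Three particles in a cube.} If $q$ is a cube of side $d\ge1$, then
\begin{equation}\label{eq:cap}
\int_{q^3}|g|^2\lesssim d^6\int_{q^3}\big(|\nabla g|^2+\1({\rm diam}\le2)|g|^2\big).
\end{equation}
Indeed, let $g_j\in L^2(q)$ be equal, on each dyadic subcube $q'$ of side $d_j=2^{-j}d$, to the mean of $g$ over $(q')^3$. The Poincar\'e inequality gives $\|g_{j+1}-g_j\|\lesssim d_j^{-2}\|\nabla g\|$. For the first $j$ with $d_j\le1$ we have $\|g_j\|^2\lesssim\int\1({\rm diam}\le2)|g|^2$. Summing bounds $\|g_0\|$, and $\int|g|^2\lesssim d^6\|g_0\|^2+d^2\|\nabla g\|^2$ gives \eqref{eq:cap}.

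Let $n_q$ be the number of particles in $q$, and put
\[
e(q)=\sum_{i:\,x_i\in q}\big(|A_i\Psi|^2+\nu_i(6)\1(i\in\cC)|\Psi|^2\big).
\]
Fix which particles lie in $q$, freeze the others, and average \eqref{eq:cap} over all triples in $q$. Integrating over the particles in $q$, we get
\begin{equation}\label{eq:cap2}
d^{-6}\int n_q\1(n_q\ge3)|\Psi|^2\lesssim\int e(q).
\end{equation}

\emph{Proof of \eqref{eq:triples} and \eqref{eq:tail}.} Let $Q$ be a cube of side $\ell$. Fix which particles lie in $Q$, and assume $n_Q\ge3$. Divide $Q$ into $K^3$ equal cubes, with $K=\max\{1,\lfloor(n_Q/4)^{1/3}\rfloor\}$. At least half of the particles lie in subcubes that contain three or more. If $K\le\ell$, then \eqref{eq:cap2} bounds $n_Q(K/\ell)^6\gtrsim n_Q^3\ell^{-6}$ by the energy in $Q$. If $K>\ell$, we use $\lceil\ell\rceil^3$ subcubes instead. These have side at most one, so the Cauchy--Schwarz inequality gives $e(Q)\gtrsim n_Q^2\ell^{-3}|\Psi|^2$ pointwise. Summing over a grid,
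\[
\Big\la\sum_Q\1(n_Q\ge3)\min\{\ell^{-6}n_Q^3,\ell^{-3}n_Q^2\}\Big\ra\lesssim\|\Psi\|_\cE^2 .
\]
We apply this to a grid of side $6\ell$ and average over its translations. The ball $B_\ell(x_i)$ lies in a single cube for a fraction $8/27$ of them. This proves \eqref{eq:triples}, which implies \eqref{eq:tail} pointwise.

\emph{Proof of \eqref{eq:pairs} and \eqref{eq:small}.} Let $\ell_*=N^{1/6}$. For $\ell\ge\ell_*$, we use \eqref{eq:tail} with $m=2s\ell^3N^{-1/2}$ and obtain
\begin{equation}\label{eq:large}
\Big\la\sum_i\nu_i(\ell)\Big\ra\lesssim\ell^3N^{1/2}\big(s\|\Psi\|^2+(s^{-1}+N^{-1/2})\|\Psi\|_\cE^2\big).
\end{equation}
For $\ell\le\ell_*$, freeze all particles except $x_i$, and let $Q$ be a cube of side $\ell_*$. Let $n^*$ be the number of frozen particles within distance $\ell$ of $Q$, and let $E\subset Q$ be the set where $\nu_i(\ell)\ge1$. Then $|E|\lesssim\ell^3n^*$. We claim that
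\[
\int_E|g|^2\lesssim\ell^2\ell_*^2\int_Q|\nabla g|^2+\ell^3\ell_*^{-3}n^*\int_Q|g|^2 .
\]
This is trivial if $n^*>\ell_*^3$. Otherwise it follows from the Sobolev--Poincar\'e bound $\int_E|g|^2\lesssim|E|^{2/3}\int_Q|\nabla g|^2+|E||Q|^{-1}\int_Q|g|^2$. For $x_i\in Q$ we have $n^*\le\nu_i(3\ell_*)$. We sum over $Q$ and $i$, and add \eqref{eq:tail} with $m=2$, to get
\[
\Big\la\sum_i\nu_i(\ell)\Big\ra\lesssim(\ell^2N^{1/3}+\ell^6)\|\Psi\|_\cE^2+\ell^3\ell_*^{-3}\Big\la\sum_i\nu_i(3\ell_*)\Big\ra .
\]
Together with \eqref{eq:large}, this proves both estimates.
\end{proof}

By (A2) and Lemma \ref{lem:F}(c), $\la h_n^0+1\ra$ is comparable to $\|\Psi\|_\cE^2$ for symmetric $\Psi$. By \eqref{eq:small} with $s$ large, the detuning is a small perturbation of this form. So there is a constant $C_0$ such that, for large $N$ and all $n\le N$,
\begin{equation}\label{eq:equiv}
h_n:=h_n^0+\eps\sum_{i<j}v_{ij}+C_0\ge1,\qquad \|\Psi\|_\cE^2\lesssim\la h_n\ra\lesssim\|\Psi\|_\cE^2 .
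\end{equation}
Up to a phase, the dynamics is $e^{-it\eps^{-2}h_N}$. The energy bound in \eqref{eq:data} says that $\la h_N\ra\lesssim1$.

For symmetric $\Psi$ with $N/2\le n\le N$ and $\|\Psi\|_\cE\le1$, Lemma \ref{lem:count} gives
\begin{equation}\label{eq:tag}
\|A_1\Psi\|^2\lesssim\eps^2,\qquad\la\nu_1(\ell)\1(\nu_1(\ell)\ge2)\ra\lesssim\ell^6\eps^2,\qquad\la\nu_1(\ell)\ra\lesssim\ell^3\eps .
\end{equation}
By the last bound and Lemma \ref{lem:F}(a), if $Y$ consists of at most three of the particles and $Z$ of the rest, then
\begin{equation}\label{eq:undress}
\big\|\big(F(Z)/F(Y,Z)-1\big)\Psi\big\|\lesssim\eps^{1/2}.
\end{equation}

\begin{lemma}[Initial states]\label{lem:data}
Let $\varphi_0\in H^1$ be normalized. After undoing the dilation, the normalized vectors $\Psi=c_NF\varphi_{0,\eps}^{\otimes N}$ satisfy \eqref{eq:data}.
\end{lemma}

\begin{proof}
By Lemma \ref{lem:F}(a), we have $\|A_1\Psi\|^2\lesssim\|\nabla\varphi_{0,\eps}\|^2\lesssim\eps^2$, and the joint density of three particles is at most $C\prod_{i=1}^3|\varphi_{0,\eps}(x_i)|^2$. Hence $\la\cW_6\ra\lesssim N^3\|\varphi_{0,\eps}\|_{L^6}^6=\|\varphi_0\|_{L^6}^6$, and $\|\Psi\|_\cE\lesssim1$. By \eqref{eq:undress}, $\Psi$ is within $O(\eps^{1/2})$ of a vector of the form $\varphi_{0,\eps}(x_1)\Phi(x_2,\dots,x_N)$.
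\end{proof}

\section{Commutator estimate}\label{sec:comm}

In this section $n=N-p$ with $p\ge1$ fixed. The vectors $\Phi(X)$ and $\Psi(x,X)$ are symmetric, with $n$ and $n+1$ particles respectively. For $\xi\in C_c^\infty(\R^3)$ let
\[
(a(\xi)\Psi)(X)=\int\overline{\xi_\eps(x)}\Psi(x,X)\dd x .
\]
For $k=1,2$ we write $X=(Y,Z)$ with $Y=(y_1,\dots,y_k)$. For $r>0$ we define $\cN_{k,r}(\xi)$ by
\[
\la\Phi,\cN_{k,r}(\xi)\Psi\ra=\eps^{\frac32-3k}\int\overline{\xi(\eps x)}\Big(\fint_{B_{r/\eps}(x)^k}\overline{\Phi(Y,Z)}\dd Y\Big)\Big(\fint_{B_{r/\eps}(x)^k}\Psi(x,Y,Z)\dd Y\Big)\dd x\dd Z .
\]
In the original variables this is the form of $K\otimes\1$, where $K:L^2(\R^{3k+3})\to L^2(\R^{3k})$ is a Hilbert--Schmidt operator independent of $N$. It satisfies
\begin{equation}\label{eq:symbol}
\la u^{\otimes k},Ku^{\otimes(k+1)}\ra=\la\xi,|u_r|^{2k}u\ra,\qquad u_r(x)=\fint_{B_r(x)}u .
\end{equation}
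We put $\cA_r(\xi)=a(-\Delta\xi)+b\,\cN_{1,r}(\xi)+\frac D2\cN_{2,r}(\xi)$.

\begin{proposition}\label{prop:comm}
Let $\xi\in C_c^\infty$ and $\eta,r\in(0,1)$. There are operators $B(\xi)$, depending on $N$ and $\eta$, such that $\|B(\xi)-a(\xi)\|\to0$ and, for all $\Phi,\Psi\in H^2$,
\begin{multline*}
\Big|\eps^{-2}\big(\la\Phi,B(\xi)h_{n+1}\Psi\ra-\la h_n\Phi,B(\xi)\Psi\ra\big)-\la\Phi,\cA_r(\xi)\Psi\ra\Big|\\
\le\big(C_\xi(\eta+r^{1/4})+o(1)\big)\|\Phi\|_\cE\|\Psi\|_\cE .
\end{multline*}
The constant $C_\xi$ does not depend on $\eta$ or $r$, and $o(1)\to0$ as $N\to\infty$ uniformly in $\Phi$ and $\Psi$.
\end{proposition}

The proposition follows from Lemmas \ref{lem:micro} and \ref{lem:replace}. In both we normalize $\|\Phi\|_\cE=\|\Psi\|_\cE=1$.

\subsection{The dressed annihilation operator}

\begin{lemma}\label{lem:theta}
There is a real, permutation symmetric $\theta\in1+C_c^2(\R^6)$ such that the compactly supported function $\Gamma=F\,h_3^0(J\theta)$ satisfies
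\[
\int_{\R^6}\Gamma=D+O(\eta),\qquad\Big|\int_{\R^6}\Gamma\rho\Big|\lesssim\eta\|\nabla\rho\|_{L^2}\quad\text{for all }\rho\in H^1(\R^6).
\]
The implicit constants are independent of $\eta$.
\end{lemma}

\begin{proof}
On $\R+C_c^2(\R^6;\R)$ consider the symmetric form
\[
\cD(\theta,\rho)=\int J\rho\,h_3^0(J\theta)=\int J^2\Big(\sum_{i=1}^3\nabla_i\theta\cdot\nabla_i\rho+W_3\theta\rho\Big),\qquad\cD(\rho)=\cD(\rho,\rho).
\]
Since $D>-\infty$, we have $\cD\ge0$ on $C_c^2$. So $\cD$ is convex on $1+C_c^2$, and there is a symmetric $\theta$ with $\cD(\theta)\le D+\eta^2$. For $\rho\in C_c^2$ we have $\cD(\theta+t\rho)\ge D$ for all real $t$. With Hardy's inequality this gives
\[
|\cD(\theta,\rho)|\le\eta\,\cD(\rho)^{1/2}\lesssim\eta\|\nabla\rho\| .
\]
Let $\theta_0=F/J\in1+C_c^2$. Then $\int\Gamma\rho=\cD(\theta,\theta_0\rho)$ and $\|\nabla(\theta_0\rho)\|\lesssim\|\nabla\rho\|$, which proves the second claim by density. Next,
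\[
\cD(\theta_0-\theta)=\cD(\theta_0)-\cD(\theta)-2\cD(\theta,\theta_0-\theta)\le C+2\cD(\theta_0-\theta)^{1/2},
\]
so $\cD(\theta_0-\theta)\lesssim1$. Therefore $\int\Gamma=\cD(\theta)+\cD(\theta,\theta_0-\theta)=D+O(\eta)$.
\end{proof}

Choose $R\ge\max\{6,\eta^{-1}\}$ such that $\theta=1$ on triples of diameter at least $R$, and let $L=3R+6$. We write
\[
f_j=f(x-x_j),\qquad\nu=\#\{j:|x-x_j|\le L\},\qquad\chi_x=\chi\Big(\sum_j\vartheta\big((x-x_j)/R\big)-1\Big),
\]
and we define
\[
m(x,X)=1+\chi_x\Big[\sum_j(f_j-1)+\sum_{j<l}\big(f_jf_l\,\theta(x,x_j,x_l)-f_j-f_l+1\big)\Big].
\]
The dressed operator is
\[
(B(\xi)\Psi)(X)=\int\overline{\xi_\eps(x)}\,m(x,X)\Psi(x,X)\dd x .
\]
For $\nu=0,1,2$ the function $m$ equals $1$, $f_j$ and $f_jf_l\theta$ respectively, where $j$ and $l$ are the particles in $B_L(x)$.

Only particles in $B_R(x)$ enter the square bracket, and there are at most two of them where $\chi_x\ne0$. Using $|\nabla\vartheta|^2\lesssim\vartheta$ as in Lemma \ref{lem:F}, we find, with constants depending on $\eta$,
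\begin{equation}\label{eq:m}
|m-1|\lesssim\1(\nu\ge1),\quad\sum_j|\nabla_jm|^2\lesssim1,\quad|\nabla_x\chi_x|^2+|\nabla_xm|^2+|\Delta_xm|+\sum_j|\Delta_jm|\lesssim\nu .
\end{equation}
Moreover, $\nabla_jm=0$ unless $x_j\in B_{3R}(x)$. Since $\int\nu\dd x\lesssim N$ and $|\xi_\eps|^2\lesssim\eps^3$, we have $\|B(\xi)-a(\xi)\|\lesssim\eps^{1/2}$.

\subsection{The microscopic commutator}
Let $S(x,y_1,y_2)=h_3^0(J\theta)/f(y_1-y_2)$. It vanishes on triples of diameter larger than $R$.

\begin{lemma}\label{lem:micro}
We have
\[
\eps^{-2}\big(\la\Phi,B(\xi)h_{n+1}\Psi\ra-\la h_n\Phi,B(\xi)\Psi\ra\big)=\la\Phi,a(-\Delta\xi)\Psi\ra+T_1+T_2+O_{\xi,\eta}(\eps^{1/2}),
\]
where
\[
T_1=\eps^{-1}\!\int\overline{\xi_\eps}\,\1(\nu=1)\sum_j(vf)(x-x_j)\overline\Phi\Psi,\qquad T_2=\eps^{-2}\!\int\overline{\xi_\eps}\,\1(\nu=2)\sum_{j<l}S(x,x_j,x_l)\overline\Phi\Psi .
\]
\end{lemma}

\begin{proof}
In this proof constants depend on $\xi$ and $\eta$, and integrals are over $(x,X)$. We use $|\xi_\eps|\lesssim\eps^{3/2}$, $|\nabla\xi_\eps|\lesssim\eps^{5/2}$, and
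\begin{equation}\label{eq:basic}
\int\nu|\Phi|^2\lesssim\eps^{-2},\qquad\int\nu\1(\nu\ge3)|\Phi|^2\lesssim1,\qquad\int\big(\nu\1(\nu\ge2)|\Psi|^2+|A_x\Psi|^2\big)\lesssim\eps^2 .
\end{equation}
The second bound follows from $\int\nu\1(\nu\ge3)\dd x\lesssim\cW_{2L}(X)$ and \eqref{eq:tail}. The third is \eqref{eq:tag}.

Substituting $\nabla_j\Phi=A_j\Phi-\nabla_jU(X)\Phi$, we compute
\[
h_{n+1}(\xi_\eps m\Phi)-\xi_\eps m\,h_n\Phi=R_0+R_1+R_2+R_3,
\]
where
\begin{gather*}
R_0=-(\Delta\xi_\eps)m\Phi,\qquad R_1=\eps\xi_\eps m\sum_jv(x-x_j)\Phi,\qquad R_2=\xi_\eps(\cL m)\Phi,\\
R_3=-2\nabla\xi_\eps\cdot\nabla_xm\,\Phi-2\xi_\eps\sum_j\nabla_jm\cdot A_j\Phi,\\
\cL m=-\Delta_xm+\sum_j\big(-\Delta_jm+2\nabla_jU(X)\cdot\nabla_jm+V(x-x_j)m\big).
\end{gather*}
We have to evaluate each $\la R_j,\Psi\ra$ up to $O(\eps^{5/2})$.

\smallskip\noindent
$\boxed{R_0}$ The bound on $\|B-a\|$, applied to $-\Delta\xi$, gives $\eps^2\la\Phi,a(-\Delta\xi)\Psi\ra+O(\eps^{5/2})$.

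\smallskip\noindent
$\boxed{R_1}$ The region $\nu\le1$ gives $\eps^2T_1$. On $\nu\ge2$ we have $|R_1|\lesssim\eps^{5/2}\nu|\Phi|$, which contributes $O(\eps^{5/2}\eps^{-1}\eps)$ by \eqref{eq:basic}.

\smallskip\noindent
$\boxed{R_2}$ If $\nu\le2$, the particles in $B_{3R}(x)$ are not crowded in $X$, so Lemma \ref{lem:F}(b) gives their $\nabla_jU$. By (A1), we find $\cL m=0$ for $\nu\le1$. For $\nu=2$ we find $f(x_j-x_l)\cL m=h_3^0(J\theta)$. This gives $\eps^2T_2$. If $\nu\ge3$, then $|\nabla_jU|^2\lesssim\nu$ for $x_j\in B_{3R}(x)$, and \eqref{eq:m} yields $|\cL m|\lesssim\nu$. This region contributes $O(\eps^{3/2}\eps)$ by \eqref{eq:basic}.

\smallskip\noindent
$\boxed{R_3}$ Write $\nabla_xm=\chi_x\sum_j\nabla_xf_j+E_0$ and $\nabla_jm=-\chi_x\nabla_xf_j+E_j$. The remainders vanish for $\nu\le1$. They satisfy $|E_0|^2\lesssim\nu$ and $\sum_{j\ge1}|E_j|^2\lesssim1$, and $E_j$ is supported in $|x-x_j|\le3R$. So $E_0$ contributes $O(\eps^{5/2}\eps^{-1}\eps)$, and the $E_j$ contribute
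\[
O\Big(\eps^{3/2}\Big(\sum_j\|A_j\Phi\|^2\Big)^{1/2}\|\1(\nu\ge2)\Psi\|\Big)=O(\eps^{5/2}).
\]
What remains is $\sum_j\chi_x\nabla_xf_j\cdot\Omega_j$, with $\Omega_j=2\xi_\eps A_j\Phi-2\nabla\xi_\eps\,\Phi$. A direct bound would only give $O(\eps^2)$, so we integrate by parts. Let $w_j=w(x-x_j)$ and $\sigma_j=-\sinh w_j$. Then $\nabla_xf_j=\nabla_x\sigma_j-\sigma_j\nabla_xw_j$, and therefore
\[
\sum_j\int\chi_x\overline{\Omega_j}\cdot\nabla_xf_j\,\Psi=-\sum_j\int\sigma_j\Big[\chi_x\overline{\Omega_j}\cdot(\nabla_x+\nabla_xw_j)\Psi+\dv_x(\chi_x\overline{\Omega_j})\Psi\Big].
\]
On the support of $\sigma_j$, Lemma \ref{lem:F}(b) and \eqref{eq:m} give
\[
|(\nabla_x+\nabla_xw_j)\Psi|+|\nabla_x\chi_x||\Psi|\lesssim|A_x\Psi|+\nu^{1/2}\1(\nu\ge2)|\Psi| .
\]
At most two of the $\sigma_j$ are nonzero where $\chi_x\ne0$. Finally, $\sum_j\|\sigma_j\Omega_j\|^2\lesssim\eps^3$ and $\sum_j\|\sigma_j\dv_x\Omega_j\|^2\lesssim\eps^5$. By the Cauchy--Schwarz inequality and \eqref{eq:basic}, the sum is $O(\eps^{5/2})$.
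\end{proof}

\subsection{From microscopic to macroscopic scales}

\begin{lemma}\label{lem:replace}
Up to errors bounded by $C_\xi(\eta+r^{1/4})+o(1)$, we have $T_1=b\la\Phi,\cN_{1,r}(\xi)\Psi\ra$ and $T_2=\frac D2\la\Phi,\cN_{2,r}(\xi)\Psi\ra$.
\end{lemma}

\begin{proof}
Here implicit constants are independent of $\eta$ and $r$, unless indicated. For $k=1,2$ set
\[
\widetilde\Phi=\eps^{-3(k-1)/2}\frac{F(Z)}{F(Y,Z)}\Phi(Y,Z),\qquad\widetilde\Psi=\eps^{-3k/2}\frac{F(Z)}{F(x,Y,Z)}\Psi(x,Y,Z).
\]
Let $\Phi_\ell(x,Z)$ and $\Psi_\ell(x,Z)$ be their means over $Y\in B_\ell(x)^k$. Let $I_\ell(x,Z)$ be the indicator that $B_\ell(x)$ contains at most $M_\ell=\eps^{1/2}\ell^{5/2}$ points of $Z$. We study
\[
\cT_k(\ell)=\int\overline{\xi(\eps x)}\,I_\ell\,\overline{\Phi_\ell}\,\Psi_\ell\dd x\dd Z,\qquad1\le\ell\le\eps^{-1}.
\]
Norms below are in $L^2(\mathrm dx\,\mathrm dZ)$.

\smallskip
\emph{Bounds at a single scale.} Let $\ell\le\ell'\le2\ell$, and let $\widehat I_\ell$ be the indicator that $B_{2\ell}(x)$ contains more than $M_\ell$ points of $Z$. We claim that
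\begin{equation}\label{eq:size}
\|\Phi_\ell\|+\|I_\ell\Psi_\ell\|\lesssim1,\qquad\|\widehat I_\ell\Phi_{\ell'}\|^2\lesssim(\eps\ell)^{1/2}.
\end{equation}
We bound each mean by the root mean square, and the same estimates hold for the latter. By symmetry, everything then reduces to Lemma \ref{lem:count}.

For $k=1$, we have $\|\Phi_\ell\|\lesssim\|\Phi\|$. Both $\|\Psi_\ell\|^2$ for $k=1$ and $\|\Phi_\ell\|^2$ for $k=2$ are at most $C(\eps\ell)^{-3}N^{-2}\la\sum_i\nu_i(2\ell)\ra\lesssim1$, by \eqref{eq:pairs}. For $k=2$, since $M_\ell\le\ell^3$, \eqref{eq:triples} gives
\[
\|I_\ell\Psi_\ell\|^2\lesssim(\eps\ell)^{-6}N^{-3}\Big\la\sum_i\nu_i(\ell)^2\,\1\big(2\le\nu_i(\ell)\le M_\ell+2\big)\Big\ra\lesssim1 .
\]
For the second claim, \eqref{eq:pairs} and \eqref{eq:tail} bound $\|\widehat I_\ell\Phi_{\ell'}\|^2$, for $k=1$ and $k=2$ respectively, by constants times
\begin{align*}
N^{-1}\big\la\#\{i:\nu_i(4\ell)>M_\ell\}\big\ra&\lesssim\eps\ell^3/M_\ell,\\
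(\eps\ell)^{-3}N^{-2}\Big\la\sum_i\nu_i(4\ell)\,\1\big(\nu_i(4\ell)\ge\max\{2,M_\ell\}\big)\Big\ra&\lesssim\eps\ell^3/M_\ell+\eps .
\end{align*}
Both are $O((\eps\ell)^{1/2})$, which proves \eqref{eq:size}.

Next, we have the gradient bounds
\begin{equation}\label{eq:grad}
\begin{aligned}
\int I_\ell\int_{B_\ell(x)^k}|\nabla_Y\widetilde\Phi|^2\dd Y\dd x\dd Z&\lesssim\eps^{3-k}\ell^3(M_\ell+3)^{k-1},\\
\int I_\ell\int_{B_\ell(x)^k}|\nabla_Y\widetilde\Psi|^2\dd Y\dd x\dd Z&\lesssim\eps^{2-k}(M_\ell+3)^k .
\end{aligned}
\end{equation}
To see this, let the derivative act on $y_1$, and average over the labels of the other distinguished particles. On the domain of integration, $B_\ell(x)$ contains at most $M_\ell+3$ particles. For $\widetilde\Phi$, the point $x$ ranges over a volume $C\ell^3$, and there are then at most $M_\ell+3$ choices for $y_2$. For $\widetilde\Psi$, the point $x$ is itself a particle. Covering $B_\ell(y_1)$ by $O(1)$ sets of diameter $\ell$ shows that there are at most $C(M_\ell+3)$ choices for it. Each averaged label gives a factor $O(N^{-1})$, and \eqref{eq:tag} gives \eqref{eq:grad}.

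\smallskip
\emph{Changing the scale.} By the Poincar\'e inequality on $B_{\ell'}(x)^k$, the squared norms of $I_{\ell'}(\Phi_\ell-\Phi_{\ell'})$ and $I_{\ell'}(\Psi_\ell-\Psi_{\ell'})$ are at most $C\ell^{2-3k}$ times the right sides of \eqref{eq:grad}. Put
\[
\sigma=(M_\ell+3)\ell^{-2}=(\eps\ell)^{1/2}+3\ell^{-2}.
\]
The resulting bounds are $(\eps\ell)^2$ and $\eps\ell\sigma$ for $k=1$, and $\eps\ell\sigma$ and $\sigma^2$ for $k=2$. All four are $O(\sigma^2)$. So the region $I_\ell=I_{\ell'}=1$ contributes $O(\sigma)$ to $\cT_k(\ell)-\cT_k(\ell')$. Where exactly one of the two indicators equals one, we have $\widehat I_\ell=1$, and we use \eqref{eq:size}. Thus
\[
|\cT_k(\ell)-\cT_k(\ell')|\lesssim(\eps\ell)^{1/4}+\ell^{-2}.
\]
Summing over dyadic scales gives
\begin{equation}\label{eq:tele}
|\cT_k(L)-\cT_k(r/\eps)|\lesssim r^{1/4}+\eta .
\end{equation}

\smallskip
\emph{The largest scale.} Let $\ell=r/\eps$. For large $N$ we have $N\le\ell^3$, so the proof of \eqref{eq:size} gives $\|\Psi_\ell\|\lesssim1$ without the indicator. We may therefore drop $I_\ell$, at the cost $O(r^{1/4})$. Then \eqref{eq:undress} removes the ratios of $F$, at the cost $O_r(\eps^{1/2})$. Hence
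\begin{equation}\label{eq:top}
\cT_k(r/\eps)=\la\Phi,\cN_{k,r}(\xi)\Psi\ra+O(r^{1/4})+o(1).
\end{equation}

\smallskip
\emph{The smallest scale.} For large $N$ we have $M_L<1$, so $I_L=1$ means that $Z$ avoids $B_L(x)$. If in addition $Y\in B_R(x)^k$, then $F(x,Y,Z)=F(x,Y)F(Z)$ and $F(Y,Z)=F(Y)F(Z)$. By symmetry,
\[
T_k=\frac{1+O(N^{-1})}{k!}\int\overline{\xi(\eps x)}\,I_L\,\Gamma_k(x,Y)\,\overline{\widetilde\Phi}\,\widetilde\Psi\dd Y\dd x\dd Z,\qquad\Gamma_1=vf^2,\quad\Gamma_2=\Gamma .
\]
By \eqref{eq:grad} and the Poincar\'e inequality, replacing $\widetilde\Phi$ by $\Phi_L$ costs $O_\eta(\eps^{1/2})$. For $k=1$ the same is true for $\widetilde\Psi$, so $T_1=b\,\cT_1(L)+o(1)$.

For $k=2$, we apply Lemma \ref{lem:theta} to $\widetilde\Psi-\Psi_L$, multiplied by a cutoff at scale $L$ that equals one on $B_{L/3}(x)^2$ and is supported in $B_L(x)^2$. With the Poincar\'e inequality this gives
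\[
\Big|\int\Gamma\,(\widetilde\Psi-\Psi_L)\dd Y\Big|\lesssim\eta\,\|\nabla_Y\widetilde\Psi\|_{L^2(B_L(x)^2)} .
\]
The constant does not depend on $L$, by scaling. Now \eqref{eq:size}, \eqref{eq:grad} and $\int\Gamma=D+O(\eta)$ yield $T_2=\frac D2\cT_2(L)+O(\eta)+o(1)$. Together with \eqref{eq:tele} and \eqref{eq:top}, this proves the lemma.
\end{proof}

\section{Proof of Theorem \ref{thm:1}}\label{sec:thm1}

The existence of initial states is Lemma \ref{lem:data}. We identify wave functions with their dilations, and we write $P_E=\1(h_n\le E)$ in each particle sector.

\subsection{Step 1: Energy cutoff}

\begin{lemma}\label{lem:spec}
For fixed $1\le E<E'$, $\xi\in C_c^\infty$ and $N-n$, we have
\[
\|(1-P_{E'})a(\xi)P_E\|+\|P_E\,a(\xi)(1-P_{E'})\|\to0 .
\]
\end{lemma}

\begin{proof}
We use Proposition \ref{prop:comm} with $\eta=r=1/2$, and put $G=(1-P_{E'})B(\xi)P_E$. Testing with $h_n^{-1}(1-P_{E'})\Phi$ and $P_E\Psi$, and using \eqref{eq:equiv}, we get $\|h_n^{-1}Gh_{n+1}-G\|\lesssim\eps^2$. Since $\|h_n^{-1}Gh_{n+1}\|\le(E/E')\|G\|$, it follows that $\|G\|\lesssim\eps^2$. The second term is treated in the same way, with the two sides exchanged.
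\end{proof}

In Steps 2--4 we fix $E$ and consider normalized solutions with $\Psi_N(t)=P_E\Psi_N(t)$.

\subsection{Step 2: The limiting hierarchy}
For $\xi_j,\xi_j'\in C_c^\infty$ consider the matrix element of $\gamma^{(p)}_{\Psi_N(t)}$ given by
\[
G_N(t)=\big\la a(\xi'_1)\cdots a(\xi'_p)\Psi_N(t),\ a(\xi_1)\cdots a(\xi_p)\Psi_N(t)\big\ra .
\]
Let $P=P_{E+2p}$. By Lemma \ref{lem:spec}, replacing every $a(\xi)$ by $PB(\xi)P$ changes $G_N$ by $o(1)$, uniformly in $t$. By Proposition \ref{prop:comm},
\[
\big\|\eps^{-2}\big(PB(\xi)P\,h_{n+1}-h_n\,PB(\xi)P\big)-P\cA_r(\xi)P\big\|\le C(\eta+r^{1/4})+o(1),
\]
with $C$ independent of $\eta$ and $r$. We differentiate the modified $G_N$ by the product rule. We then remove the projections again by Lemma \ref{lem:spec}, moving the factors on the left of $\cA_r$ to the other side of the inner product. For bounded $s$ and $t$, the result is
\begin{equation}\label{eq:hier}
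G_N(t)-G_N(s)=\int_s^tG_{N,r}(t')\dd t'+O\big((\eta+r^{1/4})|t-s|\big)+o(1).
\end{equation}
Here $G_{N,r}$ is the sum of the $2p$ expressions obtained from $G_N$ by replacing one factor $a(\xi)$ with $-i\cA_r(\xi)$.

For fixed $r$, the function $G_{N,r}$ is bounded uniformly in $N$. So the $G_N$ are asymptotically equicontinuous. Along a subsequence, every $\gamma^{(p)}_{\Psi_N(t)}$ then converges weakly-$*$ in the trace class, locally uniformly in $t$. By the weak quantum de Finetti theorem \cite{AN}, \cite[Theorem 2.2]{LNR}, the limits have the form
\[
\int|u^{\otimes p}\ra\la u^{\otimes p}|\dd\mu_t(u),
\]
where $\mu_t$ is a unique phase-invariant Borel probability measure on the unit ball of $L^2(\R^3)$.

Each term of $G_{N,r}$ is the trace of $\gamma^{(p)}$, $\gamma^{(p+1)}$ or $\gamma^{(p+2)}$ against a fixed compact operator, up to an error $O(N^{-1})$ from symmetrization. We can therefore pass to the limit in \eqref{eq:hier}, and then let $\eta\to0$. For $\cP(u)=\prod_j\overline{\la\xi_j',u\ra}\la\xi_j,u\ra$, formula \eqref{eq:symbol} gives
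\begin{equation}\label{eq:Lr}
\int\cP\dd\mu_t-\int\cP\dd\mu_s=\int_s^t\!\!\int\mathrm d\cP(u)\Big[-i\Big(-\Delta u+b|u_r|^2u+\frac D2|u_r|^4u\Big)\Big]\dd\mu_{t'}\dd t'+O(r^{1/4}).
\end{equation}

\subsection{Step 3: A bound in $H^1$}
Let $\Psi'=\Psi F(X)/F(x,X)$. By \eqref{eq:tag} and \eqref{eq:undress}, we have $\|\Psi'\|+\eps^{-1}\|\nabla_x\Psi'\|\lesssim\|\Psi\|_\cE$ and $\|\Psi-\Psi'\|\lesssim\eps^{1/2}\|\Psi\|_\cE$. Hence
\[
\|a(\xi)\Psi\|\le\big(C\|\xi\|_{H^{-1}}+o(1)\big)\|\Psi\|_\cE .
\]
For fixed $j$, Lemma \ref{lem:spec} applied with energy steps $1/j$ shows that $a(\xi)^j\Psi_N(t)$ is within $o(1)$ of the range of $P_{E+1}$. So there is $K=K(E)$, independent of $j$ and $t$, such that
\[
\|a(\xi)^{j+1}\Psi_N(t)\|\le K\|\xi\|_{H^{-1}}\|a(\xi)^j\Psi_N(t)\|+o(1).
\]
It follows that $\int|\la\xi,u\ra|^{2p}\dd\mu_t\le(K\|\xi\|_{H^{-1}})^{2p}$ for all $p$. We let $p\to\infty$ and use a countable dense set of $\xi$. This shows that every $\mu_t$ is concentrated on the weakly compact set
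\[
\mathfrak B=\{u:\|u\|_{L^2}\le1,\ \|u\|_{H^1}\le K\}.
\]

\subsection{Step 4: Identification of the limit}
As $r\to0$, $u_r\to u$ in $L^3\cap L^5$ uniformly on $\mathfrak B$. So \eqref{eq:Lr} holds with $u$ in place of $u_r$ and without the error term. For monomials with different numbers of linear and antilinear factors, both sides vanish by phase invariance. By polynomial approximation, the identity then holds for every $C^1$ function of finitely many coordinates $\la\xi_j,u\ra$. Here we take $(\xi_j)\subset C_c^\infty$ dense in $H^1$.

These coordinates map $\mathfrak B$ homeomorphically onto a compact subset of $\R^\infty$. On it, $\mu_t$ is a weakly continuous solution of the continuity equation for the vector field of \eqref{eq:NLS}, whose components are bounded and continuous.

We apply the superposition principle in $\R^\infty$ \cite[Theorem 7.1]{AT}. It states that a weakly continuous solution of a continuity equation, with a Borel vector field whose components are integrable, is the family of time marginals of a probability measure on integral curves. Almost every such curve lies in $\mathfrak B$ at all rational times, and hence at all times. It is thus a bounded, weakly continuous $H^1$ solution. Lemma \ref{lem:unique} now gives
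\begin{equation}\label{eq:push}
\mu_t=(S_t)_\#\mu_0\qquad\text{for all }t .
\end{equation}

\subsection{Step 5: Conclusion of Theorem \ref{thm:1}}
Let $\Psi_{N,0}$ satisfy \eqref{eq:data}, and put $\Psi_N^E(t)=P_E\Psi_N(t)/\|P_E\Psi_N(t)\|$. Since $h_N\ge1$ and $\la h_N\ra\lesssim1$, for large $E$ we have
\[
\|\Psi_N^E(t)-\Psi_N(t)\|\lesssim E^{-1/2}
\]
uniformly in $N$ and $t$. Given any subsequence, we apply Steps 2--4 to $\Psi_N^E$.

The first condition in \eqref{eq:data} implies $\la\varphi_0^{\otimes p},\gamma^{(p)}_{\Psi_{N,0}}\varphi_0^{\otimes p}\ra\to1$ for every $p$. Therefore
\[
\int|\la\varphi_0,u\ra|^{2p}\dd\mu_0\ge1-CE^{-1/2},
\]
with $C$ independent of $p$. Letting $p\to\infty$ shows that $\mu_0$ gives mass at least $1-CE^{-1/2}$ to the circle $\{e^{i\alpha}\varphi_0\}$. By \eqref{eq:push}, $\mu_t$ gives at least this mass to $\{e^{i\alpha}\varphi(t)\}$.

The convergence in Step 2 is locally uniform in time, and the original subsequence was arbitrary. Hence
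\[
\liminf_{N\to\infty}\ \inf_{|t|\le T}\big\la\varphi(t)^{\otimes p},\gamma^{(p)}_{\Psi_N(t)}\varphi(t)^{\otimes p}\big\ra\ge1-CE^{-1/2}.
\]
We let $E\to\infty$. Since $\varphi(t)$ is normalized, this is equivalent to convergence in trace norm. \qed

\section{Proof of Theorem \ref{thm:2}}\label{sec:thm2}

Condition (A1) holds with $w=\lambda w_0$. For (A3), note that $W_3=O(\lambda^2)$ and $J=1+O(\lambda)$. By Hardy's inequality, $\cD(\rho)\gtrsim\|\nabla\rho\|^2$ and $|\cD(1,\rho)|\lesssim\lambda^2\|\nabla\rho\|$ for $\rho\in C_c^2$. Hence $D=\int J^2W_3+O(\lambda^4)$. We expand $J^2=1-2(w_{12}+w_{13}+w_{23})+O(\lambda^2)$. Terms that are odd in one variable integrate to zero, and so
\[
D=12\lambda^3\iint w_0(y-z)\nabla w_0(y)\cdot\nabla w_0(z)\dd y\dd z+O(\lambda^4)=12\tau\lambda^3+O(\lambda^4).
\]
It remains to prove (A2). Constants below are independent of $n$ and, until Step 4, of $\lambda$.

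\subsection{Step 1: Completing the square}
For a real vector field $(Y_1,\dots,Y_n)$ with $Y_i$ and $\dv_iY_i$ bounded, we have $\la h_n^0\ra=\cK+\la P\ra$, where
\[
\cK=\sum_i\|(\nabla_i+Y_i)\Psi\|^2,\qquad P=\sum_{i\ne j}\big(|\nabla w_{ij}|^2-\Delta w_{ij}\big)+\sum_i\big(\dv_iY_i-|Y_i|^2\big).
\]
To choose $Y$, we work in the real Hilbert space $L^2(\R^3)$, with the vectors
\[
e_i=\sqrt\lambda\,\zeta(\cdot-x_i),\qquad g_i=\sqrt\lambda\,\nabla\zeta(\cdot-x_i).
\]
Operators act componentwise on $g_i$. We have
\[
\la e_i,e_j\ra=w_{ij},\qquad\la e_i,g_j\ra=\nabla w_{ij},\qquad\la g_i,g_j\ra=-\Delta w_{ij}.
\]
In particular $\|e_i\|^2=\lambda$ and $\la e_i,g_i\ra=0$. Set
\[
\kappa=1+4\lambda,\quad M=\sum_i|e_i\ra\la e_i|,\quad G=\sum_ig_i,\quad R=(1+\kappa M)^{-1},\quad\beta=RG .
\]
Let $\beta^{(i)}$ be defined like $\beta$, but with particle $i$ omitted. We choose
\[
Y_i=\la e_i,\beta^{(i)}\ra,\qquad\text{so that}\qquad\dv_iY_i=-\la g_i,\beta^{(i)}\ra .
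\]
We also use the notation
\[
\beta_i=\la e_i,\beta\ra,\quad r_i=\la e_i,Re_i\ra,\quad s_i=\la e_i,Rg_i\ra,\quad p_i=\la g_i,Mg_i\ra,\quad q_i=\la g_i,M^2Rg_i\ra .
\]
Note that $p_i=\lambda^2\pi_i$, where $\pi_i=\sum_j|\nabla w_0(x_i-x_j)|^2$.

\begin{lemma}\label{lem:P}
We have $P=\kappa^2\|M\beta\|^2+\sum_iP_i$, where
\begin{equation}\label{eq:Pi}
P_i=\kappa^2q_i-4\lambda p_i+\big[\kappa(1-\kappa r_i)^2-1\big]|Y_i|^2+\kappa(1-2\kappa r_i)s_i\cdot Y_i+\kappa|s_i|^2 .
\end{equation}
There is a constant $C_1$ such that, for small $\lambda$,
\begin{equation}\label{eq:Plow}
P_i\ge\lambda|Y_i|^2+\lambda^3(\pi_i-C_1).
\end{equation}
\end{lemma}

\begin{proof}
From $(1+\kappa M)\beta^{(i)}=G-g_i+\kappa e_iY_i$ we get $\beta^{(i)}=\beta-Rg_i+\kappa Re_iY_i$. Hence
\begin{equation}\label{eq:beta}
\beta_i=(1-\kappa r_i)Y_i+s_i,\qquad\dv_iY_i=-\la g_i,\beta\ra+\la g_i,Rg_i\ra-\kappa s_i\cdot Y_i .
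\end{equation}
The first sum in $P$ equals $\sum_ip_i+\|G\|^2-\sum_i\|g_i\|^2$. Therefore
\[
P=\la G,(1-R)G\ra+\sum_i\Big(\la g_i,(M-1+R)g_i\ra-\kappa s_i\cdot Y_i-|Y_i|^2\Big).
\]
Now $\la G,(1-R)G\ra=\kappa\sum_i|\beta_i|^2+\kappa^2\|M\beta\|^2$ and $M-1+R=\kappa^2M^2R-4\lambda M$. Inserting \eqref{eq:beta} gives \eqref{eq:Pi}.

Since $0\le r_i\le\lambda$, the square bracket in \eqref{eq:Pi} is at least $2\lambda-C\lambda^2$. Since $\la e_i,g_i\ra=0$, we have $s_i=-\kappa\la e_i,MRg_i\ra$, so $|s_i|^2\le\kappa^2\lambda q_i$. Thus the cross term is at least $-\frac12\kappa^2(q_i+\lambda|Y_i|^2)$, and
\[
P_i\ge\lambda|Y_i|^2+\tfrac12q_i-4\lambda p_i .
\]
The Cauchy--Schwarz inequality gives $p_i^2\le q_i(\|g_i\|^2+\kappa p_i)$. With $c_0=\|\nabla\zeta\|^2$, this implies $q_i\ge\lambda^3\pi_i^2/(c_0+2\lambda\pi_i)$. We obtain \eqref{eq:Plow} by treating the cases $2\lambda\pi_i\le c_0$ and $2\lambda\pi_i>c_0$ separately.
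\end{proof}

Join two particles if their distance is less than $1$, and call the connected components clusters. The vectors $e_i,g_i$ of different clusters have disjoint supports. So $Y_i$ depends only on the cluster of $i$, and $P$ is a sum over clusters. On a cluster of one or two particles we find $Y_i=\sum_j\nabla w_{ij}$, and hence $|Y_i|\lesssim\lambda$ and $P=0$.

Let $X'$ be the configuration with these small clusters deleted. Then $P(X)=P(X')$. From now on, $M$, $\beta$ and the $P_i$ refer to $X'$.

\subsection{Step 2: Expansion at bounded density}
For $z\in\Z^3$ let $Q_z\subset\Lambda_z$ be the half-open cubes with center $z$ and sides $1$ and $15$. Let $n_z$ be the number of particles of $X$ in $\Lambda_z$. We have $P=\sum_zP^z$, with
\[
P^z=\kappa^2\int_{Q_z}|M\beta|^2+\sum_{x_i\in X'\cap Q_z}P_i .
\]
If $n_z\le2$, no point of $X'$ lies within distance $1/2$ of $Q_z$, and $P^z=0$. In all cases $P^z\ge-C_1\lambda^3n_z$, by \eqref{eq:Plow}.

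Fix a large number $n_*$, and suppose that $3\le n_z\le n_*$. In this step constants may depend on $n_*$. Let $d_z=\|M\beta\|_{L^2(\Lambda_z)}$ and $\omega_i=\sum_j\nabla w_{ij}$. For $x_i$ within distance $1/2$ of $Q_z$, the vectors $Me_i$ and $Mg_i$ are $O(\lambda^{3/2})$, and $\la Mg_i,M^2g_i\ra=O(\lambda^4)$. From $R=1-\kappa MR\ge1-\kappa M$ and \eqref{eq:beta} we get
\begin{gather*}
q_i\ge\|Mg_i\|^2-C\lambda^4,\qquad s_i=\sum_jw_{ij}\nabla w_{ij}+O(\lambda^3),\\
\beta_i=\omega_i-\kappa\la e_i,M\beta\ra=\omega_i+O(\lambda^{1/2}d_z),\qquad Y_i=\omega_i+O(\lambda^2+\lambda^{1/2}d_z).
\end{gather*}
We insert these into \eqref{eq:Pi} and into $M\beta=\sum_ie_i\beta_i$. Using $\lambda^{5/2}d_z\le\lambda^4+\lambda d_z^2$, we obtain
\begin{equation}\label{eq:exp}
P^z\ge\Pi_z(X')-C(\lambda^4+\lambda d_z^2).
\end{equation}
Here, for any configuration,
\[
\Pi_z=\int_{Q_z}\Big|\sum_ie_i\omega_i\Big|^2+\sum_{x_i\in Q_z}\Big(\sum_{j,l}w_{jl}\nabla w_{ij}\cdot\nabla w_{il}-4\lambda\sum_j|\nabla w_{ij}|^2+2\lambda|\omega_i|^2+\sum_jw_{ij}\nabla w_{ij}\cdot\omega_i\Big).
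\]
The function $\Pi_z(X')$ is $O(\lambda^3)$, and it depends only on the particles of $X$ in $\Lambda_z$.

\begin{lemma}\label{lem:mean}
If the $n_z$ particles are independent and uniformly distributed in $\Lambda_z$, then $\Pi_z(X')$ has mean $2\tau\lambda^3\,15^{-9}\,n_z(n_z-1)(n_z-2)$.
\end{lemma}

\begin{proof}
All the supports involved lie well inside $\Lambda_z$, so there are no boundary effects. For two particles, the integral of $\Pi_z$ over their common translations is
\begin{equation}\label{eq:two}
2(\lambda-w_{12})|\nabla w_{12}|^2+2(\lambda-4\lambda+2\lambda+w_{12})|\nabla w_{12}|^2=0 .
\end{equation}
Now $\Pi_z(X)-\Pi_z(X')$ is the sum of $\Pi_z$ over the clusters of size two. The probability that the other particles avoid a given pair depends only on its relative position. By \eqref{eq:two}, this difference has mean zero.

We expand $\Pi_z(X)$ as a sum over tuples of distinct particles. The two-particle terms have mean zero by \eqref{eq:two}. A term in which some particle occurs only through one odd factor, $\nabla w$ or $w\nabla w$, also has mean zero. Two families remain:
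\[
\int_{Q_z}e_ie_j\,\nabla w_{il}\cdot\nabla w_{jl}\qquad\text{and}\qquad\1(x_i\in Q_z)\,w_{jl}\nabla w_{ij}\cdot\nabla w_{il},
\]
with $i,j,l$ distinct. Each such term has mean $\tau\lambda^315^{-9}$.
\end{proof}

\subsection{Step 3: Averaging with the kinetic energy}
We put
\begin{gather*}
Z_3=\sum_zn_z\1(n_z\ge3),\qquad Z_*=\sum_zn_z\1(n_z>n_*),\\
\mathrm{Err}=\lambda^2\cK+\Big\la\lambda^2\sum_{x_i\in X'}|Y_i|^2+\lambda\|M\beta\|^2+\lambda^4Z_3\Big\ra .
\end{gather*}
Both $|X'|$ and $|\cC|$ are at most $Z_3$.

Fix which particles lie in $\Lambda_z$, and let $I$ be a set of at most $n_*$ of them. Let $\Theta=O(\lambda^3)$ be a function, and let $\overline\Theta$ be its mean over $(x_i)_{i\in I}\in\Lambda_z^{|I|}$. The $L^1$ Poincar\'e inequality for $|\Psi|^2$ in these variables gives
\begin{equation}\label{eq:L1}
\begin{aligned}
\Big|\int(\Theta-\overline\Theta)|\Psi|^2\Big|&\le C(n_*)\lambda^3\sum_{i\in I}\int|\Psi||\nabla_i\Psi|\\
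&\le C(n_*)\sum_{i\in I}\int\Big(\lambda^2|(\nabla_i+Y_i)\Psi|^2+(\lambda^2|Y_i|^2+\lambda^4)|\Psi|^2\Big).
\end{aligned}
\end{equation}
When summed over cubes with $n_z\ge3$, these errors are at most $C(n_*)\mathrm{Err}$.

We first apply \eqref{eq:L1} to $\Theta=\Pi_z(X')$ for $3\le n_z\le n_*$. With \eqref{eq:exp}, Lemma \ref{lem:mean} and $c_1=4\tau15^{-9}$, we obtain
\begin{equation}\label{eq:I}
\la P\ra\ge\lambda^3\big\la c_1(Z_3-Z_*)-C_1Z_*\big\ra-C(n_*)\mathrm{Err}.
\end{equation}

Next, let $n_z>n_*$ and $x_i\in\Lambda_z$. We apply \eqref{eq:L1} with $I=\{i\}$ and $\Theta=\lambda^3\min\{\pi_i,n_*\}$. There are $\rho_0,\rho_1>0$, with $2\rho_0<\rho_1<1/2$, such that $|\nabla w_0|\ge c$ on the shell $||x|-\rho_1|\le2\rho_0$. Some ball of radius $\rho_0$, centered at a point $x_*\in\Lambda_z$, contains at least $cn_*$ of the other particles. Then $\pi_i\ge c'n_*$ whenever $||x_i-x_*|-\rho_1|\le\rho_0$, and a fixed fraction of this shell lies in $\Lambda_z$. So $\overline\Theta\ge c''\lambda^3n_*$, with $c''$ independent of $n_*$.

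We sum over $i$ and $z$. Each particle lies in $15^3$ of the cubes $\Lambda_z$, and $\pi_i\lesssim1$ for $x_i\notin X'$. Together with Lemma \ref{lem:P}, this yields
\begin{equation}\label{eq:II}
\la P\ra\ge\Big\la\|M\beta\|^2+\lambda\sum_{x_i\in X'}|Y_i|^2\Big\ra+\lambda^3\big\la(c_2n_*-C_2)Z_*-C_1Z_3\big\ra-C(n_*)\mathrm{Err},
\end{equation}
where $c_2$ and $C_2$ are independent of $n_*$.

We add $1-\eta$ times \eqref{eq:I} and $\eta$ times \eqref{eq:II}, with $\eta=\min\{1/2,c_1/(4C_1)\}$. The coefficient of $\lambda^3Z_3$ is then at least $c_1/4$. We choose $n_*$ so large that the coefficient of $Z_*$ is nonnegative. For small $\lambda$, every term of $C(n_*)\mathrm{Err}$ is absorbed by a positive term or by $\cK$. We conclude that
\begin{equation}\label{eq:lin}
h_n^0\ge\tfrac18c_1\lambda^3Z_3\ge\tfrac18c_1\lambda^3|\cC| .
\end{equation}

\subsection{Step 4: Conclusion of Theorem \ref{thm:2}}
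It remains to replace $|\cC|$ by $\cW_6$. Choose a nonzero radial $\rho\in C_c^\infty$ with $0\le\rho\le|\nabla w_0|^2$, and put $V'=-2\lambda\Delta w_0+\lambda^2\rho\le V$. Then
\[
\widehat{V'}(p)=2\lambda|p|^2\widehat\zeta(p)^2+\lambda^2\widehat\rho(p)\ge c\lambda^2(1+|p|)^{-2q}
\]
for small $\lambda$. Indeed, $\widehat\rho$ is positive near $0$, and away from $0$ the first term dominates.

Fix such a $\lambda$, and fix an even $\rho'\in C_c^\infty$ with $\rho'\ge\1_{B_6(0)}$. For small $c>0$, the continuous function $V'-c\rho'$ is positive definite. Hence
\[
\sum_{i\ne j\in\cC}V_{ij}\ge c\sum_{i\ne j\in\cC}\1(|x_i-x_j|\le6)-C|\cC| .
\]
A ball of radius $6$ contains $O(1)$ particles that are not crowded. So pairs with only one crowded member change either side by $O(|\cC|)$. Lemma \ref{lem:F}(b) and (c) now give
\[
h_n^0\ge W\ge c'\cW_6-C'|\cC| .
\]
A convex combination of this bound and \eqref{eq:lin} proves (A2). \qed

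\end{document}
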